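# Character bounds at every element of a finite reductive group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $|\chi(g)|\le f(r)\chi(1)^{\alpha(g)}$ for every irreducible character $\chi$ and every element $g$ of a finite reductive group of semisimple rank $r$. There is no hypothesis on the characteristic, the centre or the centraliser of $g$. The exponent $\alpha(g)$ is the largest relative dimension of the fixed locus of $g$ on a non-zero nilpotent coadjoint orbit. We also prove the weak Lusztig conjecture assumed by Taylor and Tiep.

## 1. Introduction

Let $G$ be a connected reductive group of semisimple rank $r$ over $k=\overline{\mathbb F}_p$. Let $F$ be the Frobenius endomorphism of an $\mathbb F_q$-structure on $G$. Fix an $F$-stable maximal torus $T$ in an $F$-stable Borel subgroup $B=TU$. Let $W$ be the Weyl group and $N=\dim G/B$. Empty maxima are $0$.

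### Previous results

For an $F$-stable Levi subgroup $L$, let $\alpha_G(L)$ be the maximum of $\dim u^L/\dim u^G$ over unipotent $1\ne u\in L$. Let $\alpha_G(L,F)$ be the same maximum over unipotent $1\ne u\in L^F$. The sharpest general bound known is

$$|\chi(g)|\le f(r)\,\chi(1)^{\alpha_G(L,F)}\qquad\text{for } g\in L^F \text{ with } C_G^\circ(g)\le L. \tag{1}$$

Bezrukavnikov, Liebeck, Shalev and Tiep [BLST] proved (1) for good $p$ and split $L$. Taylor and Tiep [TT] proved it for good $p$ and all $L$, under two hypotheses:

- $(\mathcal R)$: a compatibility between induction of character sheaves and Lusztig induction;
- $(\mathcal W)$: the weak Lusztig conjecture, stated in Theorem D below.

Both are known when $Z(G)$ is connected, and for $\mathrm{SL}_n$ and $\mathrm{Sp}_{2n}$ when $q$ is large. Thus (1) is conditional in general and excludes bad primes. It also says nothing about elements with isolated semisimple part, such as unipotent elements.

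For arbitrary non-central elements, [TT] gives the exponent $(n-2)/(n-1)$ in type $A_{n-1}$. Building on [GLT], Larsen and Tiep [LT] obtained, for quasisimple groups $S$ of Lie type, the exponent $1-c\log|g^S|/\log|S|$ with a small absolute constant $c>0$. That exponent is not sharp. However, their bound has no factor $f(r)$, and we do not supersede it when $q$ is small compared with $r$.

### New results

Let $\mathcal N=\mathcal N(G)=G\cdot\mathfrak b^\perp\subset\mathfrak g^*$ be the nilpotent cone in the dual of the Lie algebra. It is closed, and it has finitely many orbits in every characteristic [X]. Write $X^g$ for the fixed points of $g$ on $X$, and put

$$\alpha(g)=\max_{\mathcal O}\frac{\dim\mathcal O^g}{\dim\mathcal O},$$

where $\mathcal O$ runs over the non-zero orbits in $\mathcal N$ with $\mathcal O^g\neq\emptyset$.

**Theorem A.** *There is a function $f:\mathbb N\to\mathbb N$ such that, for all $p$, all $(G,F)$, all $\chi\in\operatorname{Irr}(G^F)$ and all $g\in G^F$,*
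$$|\chi(g)|\le f(r)\,\chi(1)^{\alpha(g)}.$$

This follows from a bound adapted to each character.

**Theorem B.** *There are functions $f_1,f_2\ge1$ with the following property. For every $\chi\in\operatorname{Irr}(G^F)$ there is a non-empty closed $G$-stable cone $\Omega_\chi\subset\mathcal N$ such that*

(i) $q^{\frac12\dim\Omega_\chi}\le f_1(r)\,\chi(1)$;

(ii) $|\chi(g)|\le f_2(r)\,q^{\frac12\dim\Omega_\chi^g}$ *for all* $g\in G^F$.

The next result describes the exponent and compares it with (1).

**Proposition C.**

(a) *If the root system is irreducible and $g\notin Z(G)$, then $\alpha(g)<1$.*

(b) *If $p$ is good, then $\alpha(g)$ is the maximum of $\dim(u^G\cap C_G(g))/\dim u^G$ over unipotent $1\ne u\in C_G(g)$.*

(c) *Let $g\in L^F$ with $C_G^\circ(g)\le L$. For every $p$ we have $\alpha(g)\le\max_{0\ne\xi\in\mathcal N(L)}\dim L\xi/\dim G\xi$. For good $p$ we have $\alpha(g)\le\alpha_G(L)$.*

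(d) *Let $G=\mathrm{GL}_n$ or $\mathrm{SL}_n$, and let $m$ be the largest dimension of an eigenspace of $g$. Then $\alpha(g)\le 3m/(2n)$. If $m=1$, then $\alpha(g)\le1/n$.*

So the exponent can be much smaller than in (1), even where (1) applies. For a regular element of $\mathrm{GL}_n(q)$ with eigenvalue multiplicities $n-1$ and $1$, the bound (1) gives $(n-2)/(n-1)$, while Theorem A gives $1/n$. Section 7 gives unipotent elements at which Theorems A and B are sharp.

Finally, we remove both hypotheses from the theorem of Taylor and Tiep in its original form.

**Theorem D.** *The weak Lusztig conjecture holds for all $(G,F)$ and all $p$. That is, the irreducible characters in an $F$-stable family span the same space as the characteristic functions of the $F$-stable character sheaves in that family. Consequently (1) holds for every $G$ in good characteristic.*

### Method

We expand a twist of $\chi$ in character sheaves, and bound their stalks using singular support. That character sheaves have nilpotent singular support is due to Mirković–Vilonen [MV] and Ginzburg in characteristic $0$, and to Psaromiligkos [Ps] in characteristic $p$. Lemma 3(c) refines their computation. Lemma 1 is a qualitative form of the stalk bounds of Massey and Sawin [Saw]. Lemma 3(b) is an analogue of the relation between cells and nilpotent orbits found in characteristic $0$ by Joseph and Barbasch–Vogan. We follow Lusztig [L6, L7] in treating ordinary and $F$-twisted conjugation in parallel.

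## 2. Two lemmas on singular support

Complexes are bounded constructible $\overline{\mathbb Q}_\ell$-complexes on $k$-varieties, and we fix $\overline{\mathbb Q}_\ell\cong\mathbb C$. A *constituent* of a complex is a composition factor of one of its perverse cohomology sheaves. By Gabber's theorem [Il, §4], the shifted nearby and vanishing cycle functors $\psi_f[-1]$ and $\phi_f[-1]$ preserve perversity.

A complex $K$ on a smooth variety $X$ has a singular support $SS(K)$, a closed conical subset of $T^*X$. See [Be], and [Ba, Theorem 1.5] for $\ell$-adic coefficients. We use the following properties.

- **(S1)** Let $f_1,\dots,f_j$ vanish at $x$. Suppose their differentials at $x$ are independent and span a space containing no non-zero element of $SS(K)_x$. Then $\phi_{f_j}(K|_{\{f_1=\dots=f_{j-1}=0\}})$ vanishes near $x$. This is a case of the defining property of $SS(K)$.
- **(S2)** $SS(K)$ is the closure of the set of covectors $df(x)$, where $f$ is a function near $x$ with $f(x)=0$ and $\phi_f(K)_x\neq0$. In particular, tensoring with a rank one local system does not change $SS(K)$.
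- **(S3)** $SS$ commutes with smooth pull-back.
- **(S4)** $SS(K_1\boxtimes K_2)\subset SS(K_1)\times SS(K_2)$. This is proved in [Sai] for torsion coefficients, and carries over by [Ba, Theorem 1.5(ii), (iv), (v)].

**Lemma 1.** *Let $P$ be perverse on a smooth variety $X$ of dimension $n$. If $SS(P)_x$ lies in a closed cone of dimension $\delta\geq 0$, then $\mathcal H^i(P)_x=0$ for $i>\delta-n$.*

*Proof.* Choose $f_1,\dots,f_{n-\delta}$ vanishing at $x$ whose differentials at $x$ span an $(n-\delta)$-dimensional space meeting the cone only in $0$. Put $X_j=\{f_1=\dots=f_j=0\}$. By (S1), near $x$ we have $P|_{X_j}\cong\psi_{f_j}(P|_{X_{j-1}})$. By induction, $P|_{X_j}[-j]$ is perverse near $x$. Take $j=n-\delta$ and use that perverse sheaves have no stalk cohomology in positive degrees. ∎

**Lemma 2.** *Let $\pi:X\to Y$ be a proper map of smooth varieties. Let $P$ and $Q$ be perverse sheaves such that $Q[i]$ is a direct summand of $\pi_*P$. Then for every $\eta\in SS(Q)_y$ the set*
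$$Z_\eta=\{x\in\pi^{-1}(y): d\pi_x^*(\eta)\in SS(P)\}$$
*is non-empty and has dimension at least $|i|$.*

*Proof.* Let $C\subset T^*Y$ be the set of $\eta$ for which $Z_\eta$ is non-empty of dimension at least $|i|$. The $Z_\eta$ are the fibres of a proper map to $T^*Y$, so $C$ is closed. By (S2), it suffices to show that $\phi_f(Q)_y=0$ whenever $f(y)=0$ and $df(y)\notin C$.

Shrink $Y$ around $y$ so that $f$ is defined on $Y$ and $df$ avoids $C$. Consider the perverse sheaf $\Phi=\phi_{f\pi}(P)[-1]$. By (S2), its support meets each fibre $\pi^{-1}(y')$ inside $Z_{df(y')}$, which is empty or of dimension less than $|i|$. Hence ${}^pH^j(\pi_*\Phi)=0$ for $|j|\ge|i|$, by [BBD, 4.2.4].

Vanishing cycles commute with proper push-forward, so $\phi_f(Q)[-1]$ is a direct summand of ${}^pH^{-i}(\pi_*\Phi)=0$. ∎

## 3. Hecke sheaves

For a morphism $\varphi:Y\times X\to G$ and a complex $K$ on $G$, write $K(\varphi(y,x))$ for $\varphi^*K$. Write $\int_{y\in Y}$ for push-forward with compact supports to $X$. Base change and the projection formula justify the usual manipulations of such integrals. Convolution is
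$$(K_1*K_2)(g)=\int_{x\in G}K_1(gx^{-1})\otimes K_2(x).$$

A *Kummer system* is a rank one local system on $T$ of finite order prime to $p$. We inflate Kummer systems to $B$. A complex $K$ on $G$ has *type* $(\mathcal L',\mathcal L)$ if
$$K(b'gb)\cong\mathcal L'(b')\otimes K(g)\otimes\mathcal L(b)\quad\text{on }B\times G\times B.$$
Its constituents then have the same type [BBD, 4.2.6].

A *Hecke sheaf* is a simple perverse sheaf that has a type. Those of type $(\mathcal L',\mathcal L)$ are the $M_w$ with $w\in W$ and $w\mathcal L=\mathcal L'$. Here $M_w$ is the intersection complex of the local system $\mathcal L_w(u\dot wb)=\mathcal L(b)$ on $BwB$.

We use two standard constructions.

- Let $M_1,M_2$ be Hecke sheaves of types $(\mathcal L'',\mathcal L')$ and $(\mathcal L',\mathcal L)$. A shift of $M_1\boxtimes M_2$ descends to a perverse sheaf on $G\times^BG$. Its push-forward under multiplication is denoted $M_1\star M_2$.
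- Let $M$ be a Hecke sheaf of type $(\mathcal L,\mathcal L)$. A shift of $M(x^{-1}gx)$ descends to a perverse sheaf on $G/B\times G$. Its push-forward to $G$ is denoted $\operatorname{Av}M$.

By the decomposition theorem, both are direct sums of shifted simple perverse sheaves. The constituents of the complexes $\operatorname{Av}M$ are Lusztig's *character sheaves* [L2, §§2, 12].

For a $B$-torsor $\rho$, the sheaves $R^j\rho_!\overline{\mathbb Q}_\ell$ are constant, since $B$ is connected. This gives:

**(E)** $M_1*M_2$ is an iterated extension of shifts of $M_1\star M_2$. Likewise, $\int_{x\in G}M(x^{-1}gx)$ is an iterated extension of shifts of $\operatorname{Av}M$.

Suppose that $Z(G)$ is connected. Then the stabiliser $W_{\mathcal L}$ is a Weyl group, with Kazhdan–Lusztig polynomials $P_{y,z}$ and Lusztig's function $\mathbf a$. Let $w_1$ be of minimal length in $w_1W_{\mathcal L}$, and let $z\in W_{\mathcal L}$. The following facts are known.

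- **(H1)** [L1, Theorem 1.24]. On $Bw_1yB$, with $y\in W_{\mathcal L}$, the sum of the cohomology sheaves of $M_{w_1z}$ is a direct sum of $P_{y,z}(1)$ copies of $\mathcal L_{w_1y}$. They vanish on the other double cosets. All non-zero cohomology sheaves of $M_{w_1z}$ lie in degrees of the same parity.
- **(H2)** [LY]. The graded multiplicity of $M_{w_1z}$ in $M_{w_1x}\star M_y$ is the structure constant $h_{x,y,z}$ of the Kazhdan–Lusztig basis for $W_{\mathcal L}$. So, by the definition of $\mathbf a$, the complex $M_{w_1z}[\mathbf a(z)]$ is a summand of some $M_{w_1x}\star M_y$.

For general $G$, take a regular embedding $G\subset\tilde G$, and let $\tilde T\supset T$ be the corresponding maximal torus. Write $\tilde T=T\times T''$. Then $\tilde G\cong G\times T''$ as varieties, and a Hecke sheaf on $\tilde G$ is the external product of a Hecke sheaf on $G$ and a shifted Kummer system. So restriction to $G$, shifted by $-\dim T''$, takes Hecke sheaves to Hecke sheaves, and all Hecke sheaves on $G$ arise in this way. By proper base change, this shifted restriction commutes with $\star$.

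Trivialise $T^*G=G\times\mathfrak g^*$ by left translation. For a Hecke sheaf $M$, let $\Omega(M)$ be the smallest closed $G$-stable subset of $\mathfrak g^*$ containing all the fibres $SS(M)_g$. It is a non-empty cone.

**Lemma 3.** *Let $M$ be a Hecke sheaf.*

(a) *$SS(M)_g\subset\mathfrak b^\perp$ for all $g$. Hence $\Omega(M)\subset\mathcal N$.*

(b) *If $M[i]$ is a summand of $M_1\star M_2$, then $\Omega(M)\subset\Omega(M_1)$ and $\dim\Omega(M)\le2N-2|i|$.*

(c) *If $A$ is a constituent of $\operatorname{Av}M$, then $SS(A)_g\subset\Omega(M)^g$ for all $g$.*

*Proof.* (a) Let $\xi\in SS(M)_g$. Its pull-back at $(g,1)$ under multiplication $G\times B\to G$ is $(\xi,\xi|_{\mathfrak b})$. By (S3) this lies in $SS(M\boxtimes\mathcal L)$. By (S2) and (S3), all elements of that set have second component $0$.

(b) Let $\xi\in SS(M)_g$, and apply Lemma 2 to $G\times^BG\to G$. If $g_1g_2=g$, the pull-back of $\xi$ to $(g_1,g_2)\in G\times G$ is $(g_2\xi,\xi)$. By (S3), (S4) and (a), every $[g_1,g_2]\in Z_\xi$ satisfies
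$$g_2\xi\in SS(M_1)_{g_1}\subset\mathfrak b^\perp\cap\Omega(M_1).$$
Since $Z_\xi\ne\emptyset$, we get $\xi\in\Omega(M_1)$. Moreover, $[g_1,g_2]\mapsto g_2^{-1}B$ embeds $Z_\xi$ in $\mathcal B_\xi=\{xB:\xi\in x\mathfrak b^\perp\}$. So $\Omega(M)$ lies in the closed $G$-stable set $\{\xi\in\mathcal N:\dim\mathcal B_\xi\ge|i|\}$.

Now consider the variety of triples $(\xi,xB,x'B)$ with $xB,x'B\in\mathcal B_\xi$. The pairs $(xB,x'B)$ in relative position $w$ form a variety of dimension $N+\ell(w)$. Over it, the triples form a vector bundle of rank $N-\ell(w)$. So the variety of triples has dimension $2N$, and $\dim\Omega(M)+2|i|\le2N$.

(c) Let $\xi\in SS(A)_g$, and apply Lemma 2 to $G/B\times G\to G$. By (S3), there is $x\in G$ with the following property. Put $m=x^{-1}gx$. Then the covector $(0,\xi)$ at $(x,g)$ is the pull-back of some $\eta\in SS(M)_m$ under the smooth map $(x,g)\mapsto x^{-1}gx$. That pull-back equals $(\eta-m\eta,\ x\eta)$. Hence $\xi=x\eta\in\Omega(M)$ and $g\xi=xm\eta=\xi$. ∎

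**Lemma 4.** *There is a function $b$ such that $\sum_i\dim\mathcal H^i(\operatorname{Av}M)_g\le b(r)$ for all $G$, $M$ and $g$.*

*Proof.* Translation by $Z(G)^\circ$ does not change $M$ up to isomorphism. So we may assume $g\in G'=[G,G]$.

The stalk is the cohomology of $G/B$ with coefficients in a shift of $M(x^{-1}gx)$. Partition $G/B$ according to the Bruhat cell of $xB$ and the double coset of $x^{-1}gx$. Put $U_w=U\cap\dot wU^-\dot w^{-1}$, with $\dot w\in G'$. The $|W|^2$ pieces are the varieties
$$\{(u,u_1,t,u_2)\in U_v\times U_w\times(T\cap G')\times U:\ gu\dot v=u\dot v\,u_1\dot wtu_2\}.$$
By (H1), the cohomology sheaves of the coefficient complex on each piece are sums of copies of $\mathcal L(t)$. The total number of copies is bounded in terms of $r$.

There are finitely many semisimple root data of rank $r$. For each, fix a closed embedding of the corresponding Chevalley group scheme over $\mathbb Z$ in a general linear group. Each piece is then cut out in $\mathbb A^j\times\mathbb G_m^r$, with $j\le3N$, by equations whose number and degrees are bounded in terms of $r$. The sheaf $\mathcal L(t)$ is a tensor product of Kummer sheaves in the $r$ torus coordinates. Katz [Ka, Theorem 12] bounds the sum of the compactly supported Betti numbers of such a sheaf in terms of these numerical data alone, independently of $p$ and $\mathcal L$. ∎

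## 4. Averaging

For $\sigma\in\{\mathrm{id},F\}$ put
$$(\operatorname{av}_\sigma K)(g)=\int_{h\in G}K(h^{-1}g\,\sigma(h)).$$

**Lemma 5.** *Let $M$ be a Hecke sheaf, and write its type as $(\sigma^*\mathcal L,\mathcal L_1)$. Let $\varphi,\psi:Y\to G$ be morphisms, and put $K(g)=\int_{y\in Y}M(\varphi(y)^{-1}g\,\psi(y))$. Then every constituent of $\operatorname{av}_\sigma K$ is a constituent of $\operatorname{av}_\sigma M'$, for some Hecke sheaf $M'$ of type $(\sigma^*\mathcal L,\mathcal L)$ that is a constituent of a product $M\star M''$.*

The type can always be written in this way, since $F^*$ permutes the Kummer systems.

*Proof.* Put $\kappa(y)=\psi(y)^{-1}\sigma(\varphi(y))$ and $K_0=\kappa_!\overline{\mathbb Q}_\ell$. The substitution $h'=h\varphi(y)$ gives $\operatorname{av}_\sigma K\cong\operatorname{av}_\sigma Q$, where $Q=M*K_0$.

Let $e_{\mathcal L}$ be $\mathcal L$ on $B$, extended by zero to $G$. We have $Q(bg)\cong\mathcal L(\sigma(b))\otimes Q(g)$, and $\sigma:B\to B$ is a universal homeomorphism. Hence
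$$\operatorname{av}_\sigma Q\otimes R\Gamma_c(B)\cong\int_{h\in G,\,b\in B}Q\big(b^{-1}h^{-1}g\,\sigma(h)\sigma(b)\big)\cong\operatorname{av}_\sigma(Q*e_{\mathcal L}).$$
Also $M*e_{\mathcal L_1}\cong M\otimes R\Gamma_c(B)$. Therefore
$$\operatorname{av}_\sigma K\otimes R\Gamma_c(B)^{\otimes2}\cong\operatorname{av}_\sigma(M*K_1),\qquad K_1=e_{\mathcal L_1}*K_0*e_{\mathcal L}.$$

The complex $K_1$ has type $(\mathcal L_1,\mathcal L)$, so it is an iterated extension of shifts of Hecke sheaves $M''$ of that type. By (E), $M*K_1$ is an iterated extension of shifts of constituents $M'$ of the products $M\star M''$. Now apply the triangulated functor $\operatorname{av}_\sigma$. ∎

The Lang map $\lambda(x)=x^{-1}F(x)$ is a connected Galois covering $G\to G$ with group $G^F$. If $V_\chi$ affords $\chi\in\operatorname{Irr}(G^F)$, put
$$\mathcal E_\chi=(\lambda_*\overline{\mathbb Q}_\ell\otimes V_\chi)^{G^F}.$$
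These local systems are irreducible, pairwise non-isomorphic and defined over $\mathbb F_q$. The Frobenius trace function of $\mathcal E_\chi$ is the Asai–Shintani twist $\chi^{\mathrm{sh}}$, defined on $G^F$ by
$$\chi^{\mathrm{sh}}(g)=\chi(F(x)x^{-1})=\chi(xgx^{-1})\qquad\text{for } g=x^{-1}F(x).$$

The conditions $x^{-1}F(x)\in G^F$ and $F(x)x^{-1}\in G^F$ define the same set of $x$. Both expressions map this set onto $G^F$ with fibres of size $|G^F|$. So twisting is an isometry of the space of class functions. Moreover, every value $\chi(g)$ equals $\chi^{\mathrm{sh}}(g')$ for some $G$-conjugate $g'\in G^F$ of $g$.

Say that a complex $K$ on $G$ *carries* $\chi$ if $\chi$ occurs in some $H^i_c(G,\lambda^*K)$. Equivalently, $R\Gamma_c(G,K\otimes\mathcal E_{\bar\chi})\ne0$.

**Lemma 6.** *We have $\operatorname{av}_FK\cong\bigoplus_\chi R\Gamma_c(G,K\otimes\mathcal E_{\bar\chi})\otimes\mathcal E_\chi$. So $K$ carries $\chi$ if and only if $\mathcal E_\chi[\dim G]$ is a constituent of $\operatorname{av}_FK$. In that case a shift of $\mathcal E_\chi$ is a direct summand of $\operatorname{av}_FK$.*

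*Proof.* Let $\beta(h,g)=(h^{-1}gF(h),g)$. The map $(z,x)\mapsto(x^{-1}z,\lambda(x))$ is the quotient of $G\times G$ by the diagonal action of $G^F$. Its composite with $\beta$ is $\lambda\times\lambda$. Hence $\beta_!\overline{\mathbb Q}_\ell\cong\bigoplus_\chi\mathcal E_{\bar\chi}\boxtimes\mathcal E_\chi$. The projection and Künneth formulas give the result. ∎

We now use Lusztig's theorem [L2, §25], valid for all $p$ by [L4]. Each $F$-stable character sheaf $A$ has a Weil structure, pure of weight $\dim G$, such that the trace functions $\mathcal X_A$ form an orthonormal basis of the class functions on $G^F$.

**Proposition 7.** *Let $M$ be a Hecke sheaf of type $(\mathcal L,\mathcal L_1)$ that carries $\chi$. If $\langle\chi^{\mathrm{sh}},\mathcal X_A\rangle\ne0$, then $A$ is a constituent of $\operatorname{Av}M'$, for some Hecke sheaf $M'$ of type $(\mathcal L,\mathcal L)$ that is a constituent of a product $M\star M''$.*

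*Proof.* The complex $\operatorname{av}_{\mathrm{id}}\mathcal E_\chi$ is defined over $\mathbb F_q$. By the Grothendieck trace formula, its trace function is $|G^F|\chi^{\mathrm{sh}}$. So $\chi^{\mathrm{sh}}$ is a linear combination of the trace functions of the $F$-stable constituents of this complex.

By Lemma 6, a shift of $\operatorname{av}_{\mathrm{id}}\mathcal E_\chi$ is a direct summand of $\operatorname{av}_{\mathrm{id}}\operatorname{av}_FM$. Apply Lemma 5 with $\sigma=\mathrm{id}$, $Y=G$, $\varphi=\mathrm{id}$ and $\psi=F$, and then apply (E). It follows that every constituent of $\operatorname{av}_{\mathrm{id}}\mathcal E_\chi$ is a character sheaf of the stated kind. The orthonormality of the $\mathcal X_A$ finishes the proof. ∎

## 5. A Hecke sheaf with small singular support

Let $M$ be a Hecke sheaf of type $(F^*\mathcal L,\mathcal L)$. Then $\lambda^*M$ descends to a $G^F$-equivariant complex $M^\flat$ on $G/B$. There is a $G^F$-equivariant spectral sequence
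$$H^i(G/B,M^\flat)\otimes H_c^j(B)\Rightarrow H_c^{i+j}(G,\lambda^*M).$$
In its $\chi$-isotypic part, the non-zero term with largest $i$ and $j$ survives. Hence:

$$M\text{ carries }\chi\iff\chi\text{ occurs in some }H^i(G/B,M^\flat). \tag{2}$$

**Proposition 8.** *Every $\chi\in\operatorname{Irr}(G^F)$ is carried by a Hecke sheaf $M$ with $q^{\frac12\dim\Omega(M)}\le f_1(r)\chi(1)$, where $f_1(r)\ge1$ depends only on $r$.*

*Proof.* By Lemma 3(b), it suffices to find $M$ carrying $\chi$ and an integer $i\ge0$ such that $M[i]$ is a summand of some $M_1\star M_2$ and $q^{N-i}\le f_1(r)\chi(1)$.

First let $Z(G)$ be connected. For a Kummer system $\mathcal L$, the set $\{w:w\mathcal L=F^*\mathcal L\}$, if non-empty, is a coset $w_1W_{\mathcal L}$. Take $w_1$ of minimal length. For $y\in W_{\mathcal L}$, the local system $\lambda^*\mathcal L_{w_1y}$ descends to the Deligne–Lusztig variety $X(w_1y)\subset G/B$. The alternating sum of its compactly supported cohomology is a Deligne–Lusztig character $R_y$.

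Lusztig's classification [L1, Theorem 4.23 and 4.26] attaches to $\chi$ such an $\mathcal L$, and a family $\mathcal F\subset\operatorname{Irr}(W_{\mathcal L})$, with the following properties. Let $a$ be the $a$-value of the family $\mathcal F\otimes\mathrm{sgn}$.

- The linear form $\tau$ on $\mathbb C[W_{\mathcal L}]$ given by $\tau(y)=\langle R_y,\chi\rangle$ is non-zero. It is a linear combination of matrix coefficients of members of $\mathcal F$.
- We have $\chi(1)=D(q)/n_\chi$. Here $n_\chi$ is a positive integer bounded in terms of $r$, and $D$ is a monic polynomial of degree $N-a$ whose non-zero roots are roots of unity.

The second property gives $\chi(1)\ge(q-1)^{N-a}/n_\chi$, so $q^{N-a}\le2^Nn_\chi\chi(1)$.

The elements $c_z=\sum_yP_{y,z}(1)y$ with $\mathbf a(z)\ge a$ span a two-sided ideal $J$ of $\mathbb C[W_{\mathcal L}]$. It is the sum of the matrix algebras belonging to those irreducible $E$ for which $E\otimes\mathrm{sgn}$ has $a$-value at least $a$; see [L1, Chapter 5] and [L5, Chapter 20]. In particular, $J$ maps onto $\prod_{E\in\mathcal F}\operatorname{End}(E)$. So $\tau(c_z)\ne0$ for some $z$ with $\mathbf a(z)\ge a$.

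Put $M=M_{w_1z}$. Stratifying $G/B$ by Deligne–Lusztig varieties and using (H1), we get
$$\sum_j(-1)^jH^j(G/B,M^\flat)=\pm\sum_yP_{y,z}(1)R_y.$$
The multiplicity of $\chi$ here is $\pm\tau(c_z)\ne0$, so $M$ carries $\chi$ by (2). By (H2), we may take $i=\mathbf a(z)$.

For general $G$, take a regular embedding $G\subset\tilde G$ and $\tilde\chi\in\operatorname{Irr}(\tilde G^F)$ above $\chi$. The index of $G^FZ(\tilde G)^F$ in $\tilde G^F$ is at most $|Z(G)/Z(G)^\circ|\le2^r$. So $\tilde\chi(1)\le2^r\chi(1)$.

Choose $\tilde M$ and $i$ for $\tilde\chi$ as above, and let $M$ be the shifted restriction of $\tilde M$ to $G$. Then $M[i]$ is a summand of a product of Hecke sheaves on $G$. On $G/B=\tilde G/\tilde B$, the complexes $M^\flat$ and $\tilde M^\flat$ agree $G^F$-equivariantly up to shift. So $M$ carries $\chi$ by (2). ∎

## 6. Proofs of Theorems A and B

*Proof of Theorem B.* Take $M$ from Proposition 8 and put $\Omega_\chi=\Omega(M)$. Then (i) holds.

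Write $\chi^{\mathrm{sh}}=\sum_{A\in\mathcal S}c_A\mathcal X_A$ with all $c_A\ne0$. Since $\chi^{\mathrm{sh}}$ has norm $1$, we have $|c_A|\le1$. By Proposition 7, each $A\in\mathcal S$ is, up to shift, a direct summand of some $\operatorname{Av}M'$. These $M'$ all have the same type, so there are at most $|W|$ of them. By Lemma 4, for every $g$,
$$\sum_{A\in\mathcal S}\sum_i\dim\mathcal H^i(A)_g\le|W|\,b(r).$$

Fix $g\in G^F$ and put $\delta=\dim\Omega_\chi^g$. For $A\in\mathcal S$, Lemma 3(b) and (c) give
$$SS(A)_g\subset\Omega(M')^g\subset\Omega_\chi^g.$$
By Lemma 1, $\mathcal H^i(A)_g=0$ for $i>\delta-\dim G$.

Since $A$ is pure of weight $\dim G$, the Frobenius eigenvalues on $\mathcal H^i(A)_g$ have absolute value at most $q^{(\dim G+i)/2}$. In the degrees that occur, this is at most $q^{\delta/2}$. Therefore
$$|\chi^{\mathrm{sh}}(g)|\le|W|\,b(r)\,q^{\delta/2}.$$
The right side depends only on the $G$-conjugacy class of $g$, so the same bound holds for $|\chi(g)|$. As $|W|$ is bounded in terms of $r$, this proves (ii). ∎

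*Proof of Theorem A.* The cone $\Omega_\chi$ is a finite union of orbits, so $\dim\Omega_\chi^g\le\alpha(g)\dim\Omega_\chi$. Since $0\le\alpha(g)\le1$, Theorem B gives
$$|\chi(g)|\le f_2(r)\big(f_1(r)\chi(1)\big)^{\alpha(g)}\le f_1(r)f_2(r)\,\chi(1)^{\alpha(g)}.\qquad∎$$

## 7. The exponent

*Proof of Proposition C.* Every element of $\mathcal N$ is contracted to $0$ by a cocharacter. So $0$ is the only $G$-fixed point of $\mathcal N$.

(a) If $\dim\mathcal O^g=\dim\mathcal O$, then $g$ acts trivially on the irreducible variety $\mathcal O$. The kernel of the action on $\mathcal O$ is then a normal subgroup properly containing $Z(G)$, so it is $G$. Hence $\mathcal O=\{0\}$.

(b) The map $G\to G_{\mathrm{ad}}$ is bijective on unipotent elements. We claim that the dual of its differential gives a bijection $\mathcal N(G_{\mathrm{ad}})\to\mathcal N(G)$. It is surjective on these cones because it identifies the two spaces $\mathfrak b^\perp$. Its kernel has only zero weights, so consists of $G$-fixed vectors $\zeta$. If $\xi$ and $\xi+\zeta$ are both nilpotent, then contracting $\xi$ to $0$ shows that $\zeta$ is nilpotent. So $\zeta=0$, which proves the claim.

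Thus both quantities in (b) depend only on the image of $g$ in $G_{\mathrm{ad}}$. We may therefore assume that $G$ is a product of general linear groups and simply connected simple groups not of type $A$. As $p$ is good, $\mathfrak g\cong\mathfrak g^*$ equivariantly, and a Springer isomorphism identifies $\mathcal N$ with the unipotent variety. This proves (b).

(c) Let $s$ be the semisimple part of $g$. The hypothesis is equivalent to $C_G^\circ(s)\le L$ [TT, §13]. Identify $\mathfrak l^*$ with the fixed space of $Z(L)^\circ$ in $\mathfrak g^*$. Then $(\mathfrak g^*)^g\subset(\mathfrak g^*)^s\subset\mathfrak l^*$.

If $\xi\in\mathcal N\cap\mathfrak l^*$, then $Z(L)^\circ$ has a fixed point on the projective variety $\mathcal B_\xi$. The corresponding Borel subgroup meets $L$ in a Borel subgroup of $L$, so $\xi\in\mathcal N(L)$. Hence $\mathcal O^g$ lies in $\mathcal O\cap\mathcal N(L)$, which is a finite union of $L$-orbits. This gives the first inequality.

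The second follows from (b), because unipotent elements of $C_G(s)$ lie in $C_G^\circ(s)\le L$.

(d) Identify $\mathcal N$ with the nilpotent matrices, and view $V=k^n$ as a $k[t]$-module via $g$. Let $\mathcal O$ consist of matrices of rank $\rho>0$. Each $x\in\mathcal O^g$ is a module endomorphism. It factors as $V\twoheadrightarrow V'\hookrightarrow V$, uniquely up to $\operatorname{Aut}(V')$, and there are finitely many possible isomorphism types of $V'$.

Let $i=(c,j)$ run over pairs consisting of an eigenvalue $c$ and an integer $j\ge1$. Let $n_i$ and $\rho_i$ be the numbers of Jordan blocks with eigenvalue $c$ and size at least $j$ in $V$ and $V'$ respectively. Keep only those $i$ with $n_i>0$. Then $\rho_i\le n_i\le m$, $\sum n_i=n$ and $\sum\rho_i=\rho$.

Both $\operatorname{Hom}(V,V')$ and $\operatorname{Hom}(V',V)$ have dimension $\sum n_i\rho_i$, and $\operatorname{Aut}(V')$ has dimension $\sum\rho_i^2$. So the $x$ with image of a given type form a set of dimension at most
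$$\sum_i\rho_i(2n_i-\rho_i)\le m\sum_i\Big(2\rho_i-\frac{\rho_i^2}{n_i}\Big)\le\frac mn\big(n\rho+\rho(n-\rho)\big).$$
The last step is the Cauchy–Schwarz inequality.

On the other hand, $\dim\mathcal O=n^2-\sum\mu_j^2$ for a partition $\mu$ of $n$ with largest part $n-\rho$. Hence $\dim\mathcal O\ge n\rho$ and $\dim\mathcal O\ge2\rho(n-\rho)$. It follows that $\dim\mathcal O^g\le\frac{3m}{2n}\dim\mathcal O$. If $m=1$, the first sum in the display equals $\rho$, which is at most $\frac1n\dim\mathcal O$. ∎

**Sharpness of Theorem A at regular unipotent elements.** Let $G^F=\mathrm{SL}_n(q)$ with $n\ge2$ and $n\mid q-1$. The diagonal automorphisms act on classes and characters through a cyclic group of order $n$. The regular unipotent elements form $n$ classes, with representatives $u_j$ for $j\in\mathbb Z/n$. These classes are permuted cyclically and have centralisers of order $nq^{n-1}$.

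A $\mathrm{GL}_n(q)$-class in $\mathrm{SL}_n(q)$ splits into $d$ classes, where $d$ is the greatest common divisor of $q-1$ and the Jordan block sizes. So exactly $n^2$ classes lie in free orbits, namely those of the $zu_j$ with $z$ central. By Brauer's permutation lemma, exactly $n^2$ irreducible characters lie in free orbits.

Let $\zeta$ be a primitive $n$-th root of unity. The sum $S(\chi)=\sum_j\zeta^j\chi(u_j)$ vanishes for all the other characters. Column orthogonality gives $\sum_\chi|S(\chi)|^2=n^2q^{n-1}$. Hence $|\chi(u_j)|\ge q^{(n-1)/2}/n$ for some $\chi$ and $j$. Since $\chi(1)=O_n(q^{n(n-1)/2})$, the exponent $1/n$ cannot be lowered.

**Sharpness of Theorem B.** Let $G=\mathrm{Sp}(V)$ with $\dim V=2n$, and let $q$ be odd and large. Let $\chi_\pm$ be the constituents of a Weil character, of degrees $(q^n\pm1)/2$. By (i), $\dim\Omega_{\chi_\pm}\le2n$. So these cones lie in the closure $V/\{\pm1\}$ of the minimal orbit.

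For unipotent $g$, (ii) then gives $|\chi_\pm(g)|\le f_2(n)q^{\frac12\dim V^g}$. By [Ho], $|\chi_+(g)+\chi_-(g)|=q^{\frac12\dim V^g}$. So (ii) is attained, up to a constant, at every unipotent element.

## 8. The weak Lusztig conjecture

Let $\preceq$ be the preorder on Hecke sheaves generated by declaring $M'\preceq M$ when $M'$ is a constituent of some $M\star M''$ or $M''\star M$. Its equivalence classes are the *two-sided cells*. They correspond to the families of [TT], that is, to the $W$-orbits of pairs consisting of a Kummer system (equivalently, an element of the dual torus) and a two-sided cell of its stabiliser [L6, §1].

We use Lusztig's descriptions of the family $\mathbf c_A$ of a character sheaf $A$ and the family $\mathbf c_\chi$ of an irreducible character $\chi$.

- **(C1)** $A$ is a constituent of $\operatorname{Av}M$ for some $M\in\mathbf c_A$. If $A$ is a constituent of $\operatorname{Av}M'$, then $\mathbf c_A\preceq M'$. See [L2, §§14, 16] and [L6].
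- **(C2)** $\chi$ occurs in $H^*(G/B,M^\flat)$ for some $M\in\mathbf c_\chi$. If $\chi$ occurs in $H^*(G/B,M'^\flat)$, then $\mathbf c_\chi\preceq M'$. See [L1, Theorems 3.8 and 4.23] for connected centre. The general case follows by restriction from a regular embedding; see also [L7].

*Proof of Theorem D.* Both bases are orthonormal. So it suffices to show that $\langle\chi,\mathcal X_A\rangle\ne0$ implies $\mathbf c_A=\mathbf c_\chi$.

We first recall why $\mathcal X_A$ is an eigenfunction of twisting, an observation of Eftekhari and Shoji (see [Sh]). By conjugation equivariance, each $g$ acts on the stalk $A_g$. These actions form an automorphism of the simple perverse sheaf $A$, so they are given by a single scalar. For $g=x^{-1}F(x)\in G^F$, transport by $x$ identifies Frobenius on $A_{xgx^{-1}}$ with Frobenius on $A_g$ composed with the action of $g^{\pm1}$, for a fixed sign. Thus $\mathcal X_A^{\mathrm{sh}}$ is a non-zero multiple of $\mathcal X_A$.

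Now suppose $\langle\chi,\mathcal X_A\rangle\ne0$. Since twisting is an isometry, $\langle\chi^{\mathrm{sh}},\mathcal X_A\rangle\ne0$.

By (C2) and (2), some $M\in\mathbf c_\chi$ carries $\chi$. By Proposition 7, $A$ is a constituent of $\operatorname{Av}M'$ for some $M'\preceq M$. By (C1), $\mathbf c_A\preceq\mathbf c_\chi$.

Conversely, the trace of Frobenius on $R\Gamma_c(G,A\otimes\mathcal E_{\bar\chi})$ is $|G^F|\langle\mathcal X_A,\chi^{\mathrm{sh}}\rangle\ne0$. So $A$ carries $\chi$. Choose $M\in\mathbf c_A$ such that a shift of $A$ is a summand of $\operatorname{Av}M$. Then $\operatorname{Av}M$ carries $\chi$.

By the Bruhat decomposition of $G/B$, the complex $\operatorname{Av}M$ is an iterated extension of shifts of the complexes
$$K_w(g)=\int_{u\in U_w}M\big((u\dot w)^{-1}g\,u\dot w\big).$$
So some $K_w$ carries $\chi$. By Lemma 6, and Lemma 5 with $\sigma=F$, some Hecke sheaf $M'\preceq M$ of a type $(F^*\mathcal L,\mathcal L)$ carries $\chi$. By (2) and (C2), $\mathbf c_\chi\preceq\mathbf c_A$. Hence $\mathbf c_A=\mathbf c_\chi$.

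It remains to deduce (1) for good $p$. We have proved $(\mathcal W)$ for every group and every Frobenius endomorphism. Hypothesis $(\mathcal R)$ holds for $q>q_0$, where $q_0$ depends only on the Dynkin diagram [L3, Theorem 1.14 and Proposition 9.2]. So for $q>q_0$, the main theorem of [TT] gives (1). For $q\le q_0$ we have $|\chi(g)|\le\chi(1)\le|G_{\mathrm{ad}}^F|^{1/2}$, which is bounded in terms of $r$ and can be absorbed into $f(r)$. ∎
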